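\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{interpretation}{Interpretation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CC}{\mathbf C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exc}{\mathcal E}
\newcommand{\Grad}{\mathcal M}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\VarTan}{Var\,Tan}

\title{Unique tangents to stationary integral varifolds\\ at cones with crossing sheets}
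\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a stationary integral $m$-varifold in $\R^{m+1}$ has a unique tangent at a point whenever one tangent there is the multiplicity one cone over an immersed minimal hypersurface of the sphere with transversal double crossings. The varifold is required to be a cycle modulo $2$, unless no crossing angle equals $\pi/3$. This extends the theorem of L.~Simon (Ann.\ of Math., 1983) to a class of cones whose singular set has codimension one. We assume neither stability, nor integrability, nor the absence of density gaps.

We also show that every stationary desingularization close to such a hypersurface has strictly smaller area.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General context}

A singular point of a minimal surface is usually studied by magnifying the surface about it. Compactness gives limits, the \emph{tangent varifolds}, but only along subsequences. Whether different subsequences can give different limits was asked by Allard \cite[p.~460]{Allard}.

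Kol\'a\v r \cite{Kolar} showed that they can, even for stationary rectifiable $2$-varifolds in $\R^4$. His varifolds consist of sheets of arbitrarily small density. This leaves the case of integer density, which is the one that contains minimal submanifolds and their limits.

In that case the main tool is Simon's theorem \cite{Simon83}: a multiplicity one tangent cone with a smooth embedded link is unique. Its proof writes the spherical sections of the varifold as graphs over the link, and applies a \L ojasiewicz inequality to the area of these graphs.

The first of these steps fails as soon as two sheets of the link cross. A crossing can be replaced by a row of arbitrarily small handles, modelled on Scherk's singly periodic surface. For instance, Lawson's embedded minimal surfaces $\xi_{g,1}\subset\Sph^3$ \cite{Lawson} converge to two great spheres as $g\to\infty$; see \cite{CS} for crossing Clifford tori. Hence closeness to such a cone gives no bound on the topology, and it does not force the varifold to have any singular points near the crossing. Conceivably the handles could appear and disappear infinitely often as the scale decreases, each time pushing the cone a little further. We show that this cannot produce a second tangent.

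\subsection{Known results}

Tangents are unique for stationary $1$-varifolds with density bounded away from zero \cite{AA76}, for soap films in $\R^3$ \cite{Taylor} and for two-dimensional area-minimizing currents \cite{White83}. For smooth embedded links, \cite{Simon83} removed the integrability assumption of Allard and Almgren \cite{AA81}.

Results for singular links mostly concern particular cones, under further hypotheses. For cylinders see \cite{Simon93,Simon94,Sz,FTW}, for polyhedral cones \cite{CES}, and for pairs of planes tangent to two-valued graphs \cite{BK}. These papers use a minimizing property, a graph structure, or the \emph{no gaps} condition, which asks for points of full density all along the singular set of the cone. A row of handles violates each of them.

Two recent papers are the closest to ours. Y.~Li \cite{Li} proves uniqueness for special Lagrangians at cones whose links are immersed surfaces with transverse double points. Bi \cite{Bi} classifies the embedded minimal surfaces in $\R^3$ with density two at infinity. On the way he proves that a transversal pair of planes is their unique tangent cone at infinity, allowing for handles along the axis.

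\subsection{The question and the main result}

By a \emph{crossing cone} we mean the multiplicity one cone over a closed immersed minimal hypersurface of $\Sph^m$ which has no triple points and is transversal at its double points (Definition~\ref{d:cone}). Examples are the sum of any two cones whose links are smooth, embedded and transversal to each other, and the cones over Otsuki's rotational hypersurfaces \cite{Otsuki}.

We prove the following (see Theorems~\ref{t:unique} and~\ref{t:area}).

\begin{theorem}\label{t:main}
Let $V$ be a stationary integral $m$-varifold in a neighbourhood of $0\in\R^{m+1}$, $m\ge2$, and let $\CC\in\VarTan_0V$ be a crossing cone. Assume that $V$ is a cycle modulo $2$, or that no crossing angle of $\CC$ equals $\pi/3$. Then $\CC$ is the only tangent varifold to $V$ at $0$.
\end{theorem}

The first alternative holds for every minimal hypersurface with isolated singularities, and for every limit of smooth properly immersed ones. Nothing is assumed about the Jacobi fields of $\CC$, or about the singular set and the topology of $V$.

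Theorem~\ref{t:main} does not settle Allard's question for all integral varifolds. Our proof does not reach links with triple points or with higher multiplicity (Remark~\ref{r:limits}).

The proof never classifies the possible handles. It shows that anything which is not a graph \emph{lowers} the mass, by an amount proportional to its own mass, while the force it exerts on the sheets is at most of the same order. The monotonicity formula does not allow the mass ratio to fall below that of $\CC$. Together these facts give the one side of a \L ojasiewicz inequality that is needed at a point (Proposition~\ref{p:main}).

Several ingredients are borrowed. The finite-dimensional reduction is Simon's \cite{Simon83}, and comparison cones that are only almost minimal appear in \cite{Sz}. The test field transversal to the singular set comes from \cite{Simon93}, and the tilt along the axis is used to measure handles in \cite{Bi}. The Lipschitz approximation follows the method of \cite{Allard}. A one-sided comparison of mass and tilt, there near planes of higher multiplicity, is central in \cite{OAI}.

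\section{Notation and definitions}

Open balls in $\R^{m+1}$ are denoted by $B_r(z)$, with $B_r=B_r(0)$, and $\omega_m$ is the volume of the unit $m$-ball. For $k\in\mathbb N$ let
\[
 A_k=\{z : 2^{-k}<|z|<2^k\}.
\]
The orthogonal projection onto a subspace $L$ is $P_L$. A hyperplane $S$ is identified with its unit normal $\pm\nu$.

\subsection{Varifolds. The first variation. Tangents}

We refer to \cite{Allard,SimonBook}. The weight of a varifold $V$ is $\mu_V$, and its first variation is $\delta V(Y)=\int\diver_SY\dd V$. We write $V_s$ for $V$ magnified about $0$ by the factor $2^s$. Thus $\VarTan_0V$ consists of the limits of $V_{s_j}$ with $s_j\to\infty$.

For stationary $V$ let $\Theta_V(r)=\mu_V(B_r)/(\omega_mr^m)$. The monotonicity formula reads
\begin{equation}\label{e:mono}
 \Theta_V(r_2)-\Theta_V(r_1)=\frac1{\omega_m}\int_{B_{r_2}\setminus B_{r_1}}\frac{(z\cdot\nu)^2}{|z|^{m+2}}\dd V .
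\end{equation}
An integral varifold is a \emph{cycle modulo $2$} if the flat chain modulo $2$ carried by its points of odd density has no boundary.

We use the following facts.
\begin{itemize}
\item Stationary integral varifolds with locally bounded masses form a compact class, and their tangents are cones. Convergence is smooth near any point where the limit is a smooth hypersurface of multiplicity one \cite{Allard}.
\item Such limits of cycles modulo $2$ are cycles modulo $2$ \cite{White09}.
\item A stationary integral $1$-varifold is locally a finite sum of segments \cite{AA76}.
\end{itemize}

\subsection{Crossing cones}

\begin{definition}\label{d:cone}
Let $\Sigma$ be a closed $(m-1)$-manifold, not necessarily connected or orientable, and let $f\colon\Sigma\to\Sph^m$ be a minimal immersion. Assume that each point has at most two preimages, and that the two tangent spaces at each double point are different. The angle in $(0,\pi/2]$ between them is a \emph{crossing angle}. The varifold $\CC$ of the immersion $(r,p)\mapsto rf(p)$, $r>0$, is a \emph{crossing cone}.

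A stationary integral $m$-varifold $V$ is \emph{admissible} (for $\CC$) if it is a cycle modulo $2$, or if no crossing angle equals $\pi/3$.
\end{definition}

From now on $\CC$ is fixed. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\CC$. Any further dependence is shown by a subscript or stated explicitly.

\subsection{An example}

\begin{example}\label{x:scherk}
Let $L\subset\R^{m+1}$ be a subspace of dimension $m-1$ and let $X=P_{L^\perp}z$. Then
\begin{equation}\label{e:flat}
 \diver_SX=2-|P_{L^\perp}\nu|^2=1+|P_L\nu|^2 .
\end{equation}
Take Scherk's surface in $\R^3$ with axis $L$ and period $1$. Integrate \eqref{e:flat} over one period, inside the cylinder of radius $R$. The four wings give
\[
 \text{area}=4R-\int|P_L\nu|^2+o(1)\qquad\text{as }R\to\infty .
\]
\end{example}

\begin{interpretation}
Two crossing planes have area $4R$ per period. The handles save exactly their tilt in the direction of the axis. Nothing about Scherk's surface was used except stationarity and its behaviour far from the axis.
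\end{interpretation}

\subsection{Two kinds of flat varifolds}

The next lemma identifies the blow-ups that we shall meet.

\begin{lemma}\label{l:flat}
Let $W$ be a stationary integral $m$-varifold in $\R^{m+1}$.

1. If almost every tangent plane of $W$ is one of two hyperplanes $P_1,P_2$, then $W$ is a locally finite sum of translates of $P_1$ and $P_2$.

2. Assume that $\Theta_W(R)\le2$ for all $R$, and that almost every tangent plane contains a fixed subspace $L$ of dimension $m-1$. Then one of the following holds.
\begin{itemize}
\item[(a)] $W$ is a sum of at most two affine hyperplanes.
\item[(b)] $W$ is not a cycle modulo $2$, and there are hyperplanes $S_1,S_2$ at the angle $\pi/3$ with $\limsup_{R\to\infty}R^{-m}W(B_R\times\{S_i\})\ge c(m)>0$ for $i=1,2$.
\end{itemize}
\end{lemma}

\begin{proof}
1. We may assume $P_1\ne P_2$. Let $\nu_1,\nu_2$ be the normals, and write $\mu_W=\mu_1+\mu_2$ according to the tangent plane. Testing with the fields $g\nu_1$, $g\in C_c^1$, shows that $\mu_2$ is invariant under translations along the projection of $\nu_1$ to $P_2$. The same holds with the indices exchanged.

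The fields $gw$, $w\in P_1\cap P_2$, show that $\mu_W$ is invariant along $P_1\cap P_2$. Translations preserve tangent planes, so each $\mu_i$ is invariant too. Thus $\mu_i$ is invariant along all of $P_i$, and the claim follows from integrality.

2. The fields $gw$, $w\in L$, show that $W=W_0\times L$. Here $W_0$ is a stationary integral $1$-varifold in the plane $L^\perp$, with density at most $2$ at infinity. If some point has density $2$, then by \eqref{e:mono} $W_0$ consists of four balanced unit rays, and hence of two lines. Otherwise each vertex of $W_0$ has density $3/2$, so it joins three simple edges at angles $2\pi/3$. If there is no vertex, (a) holds.

Suppose there is a vertex. Then $W$ is not a cycle modulo $2$. The edges of the component of this vertex have three unoriented directions. Choose any two of them and walk from the vertex along edges of these two directions only. The path turns by $\pi/3$ alternately left and right, so it goes to infinity. Hence the two directions together carry length at least $R-\mathrm{const}$ in $B_R$. Since this is true for each pair, at least two of the three directions satisfy the bound in (b).
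\end{proof}

\section{The comparison cones}

\subsection{The finite-dimensional family}

Sections of the normal line bundle of $f$ are written as functions, by means of a local unit normal. No formula below depends on its sign.

For a small section $u$ let $f_u=(f+u\nu)/|f+u\nu|$. Let $\mathcal A(u)$ be the area of $f_u$ and $\Grad(u)$ the $L^2$ gradient of $\mathcal A$. Denote by $K$ the kernel of the Jacobi operator of $f$, and by $\Pi$ the $L^2$ projection onto $K$.

We use the Lyapunov--Schmidt reduction of \cite{Simon83}; see also \cite[\S3.12--3.14]{SimonETH}. It takes place on $\Sigma$, so self-intersections play no role. It gives a real analytic map $\xi\mapsto u_\xi\in C^{8,1/2}$, defined near $0\in K$, such that
\[
 u_\xi=\xi+O(|\xi|^2),\qquad \Grad(u_\xi)\in K,\qquad \xi\mapsto\mathcal A(u_\xi)\text{ is real analytic}.
\]
Put $h=h(\xi)=\|\Grad(u_\xi)\|_{L^2}$ and $\Theta_\xi=\mathcal A(u_\xi)/(m\omega_m)$, so that $\Theta_0$ is the density of $\CC$. The gradient of $\xi\mapsto\Theta_\xi$ is $O(h)$. By \L ojasiewicz's inequality \cite{Loj} there is therefore $\beta\in(1/2,1)$ such that, for small $\xi$,
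\begin{equation}\label{e:loj}
 |\Theta_\xi-\Theta_0|\lesssim h^{2\beta}.
\end{equation}

The \emph{comparison cone} is the immersion
\[
 F_\xi(r,p)=rf_{u_\xi}(p)\qquad\text{of}\qquad M=(0,\infty)\times\Sigma .
\]
We give $M$ and $\Sigma$ the induced metrics, and put $M_k=(2^{-k},2^k)\times\Sigma$. Let $\nu_\xi$ be the normal, $A$ the second fundamental form and $H$ the scalar mean curvature, so that a normal variation $\psi$ changes area by $-\int H\psi$.

On the link, $H$ equals $-\Grad(u_\xi)$ times a function which tends to $1$ in $C^1$ as $\xi\to0$. Since $K$ has finite dimension,
\begin{equation}\label{e:H}
 \|H\|_{C^1(M_{16})}\lesssim h,\qquad \Big|\int_\Sigma H\,\Grad(u_\xi)\Big|\ge h^2/2 .
\end{equation}
The Jacobi operator of the link is $\mathcal L_\xi=\Delta_\Sigma+|A|^2+m-1$.

\subsection{Sheets and the excess}

Fix a smooth function $\zeta_0\ge0$ on $\Sigma$ which vanishes near the double points and satisfies $\int\zeta_0\kappa^2>0$ for all $\kappa\in K\setminus\{0\}$.

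Let $\rho>0$. A \emph{sheet at} $z\ne0$ is a point $q\in M$ such that
\[
 z=F_\xi(q)+x\,\nu_\xi(q),\qquad |x|<\rho|z| .
\]
We fix $\rho$ so small that the following holds for all small $\xi$.
\begin{itemize}
\item There are at most two sheets at $z$. For each of them $q$ and $x$ depend smoothly on $z$, and $\nabla x=\nu_\xi(q)$.
\item If there are two, then $1-(\nabla x_1\cdot\nabla x_2)^2\ge100\rho^2$.
\item If a sheet at $z$ lies over a fixed small neighbourhood of $\spt\zeta_0$, it is the only one.
\end{itemize}
Define
\[
 e_\xi(z,\nu)=\min\Big\{\rho^2,\ \min_{\text{sheets at }z}\Big(\frac{x^2}{|z|^2}+1-(\nu\cdot\nabla x)^2\Big)\Big\}.
\]
This function is continuous in $(\xi,z,\nu)$ and invariant under dilations. If $e_\xi(z,\nu)<\rho^2$, exactly one sheet attains the minimum. Changing $\xi$ to $\xi'$ changes $x/|z|$ and $\nabla x$ by $O(|\xi-\xi'|)$, so
\begin{equation}\label{e:change}
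 e_\xi\lesssim e_{\xi'}+|\xi-\xi'|^2 .
\end{equation}

Now we build the curved analogue of Example~\ref{x:scherk}. Let $\zeta\colon\R\to[0,1]$ be smooth and even, equal to $1$ on $[-\rho/2,\rho/2]$ and supported in $(-\rho,\rho)$. At points with two sheets, let $L(z)$ be the orthogonal complement of $\nabla x_1$ and $\nabla x_2$. Let $a_1,a_2\in L(z)^\perp$ satisfy $a_i\cdot\nabla x_j=\delta_{ij}$, and put
\[
 \chi=\zeta(x_1/|z|)\,\zeta(x_2/|z|),\qquad X=\chi\,(x_1a_1+x_2a_2),\qquad t(z,\nu)=\chi\,|P_{L(z)}\nu|^2 .
\]
Elsewhere $\chi$, $X$ and $t$ are zero. Then
\begin{equation}\label{e:Xnormal}
 X\cdot\nabla x=\chi\,x\qquad\text{for every sheet}.
\end{equation}
Let $\mathcal S_\xi=\{x_1=x_2=0\}$ be the crossing set, and let $d(z)=\min\{1,\dist(z,\mathcal S_\xi)\}$. On $\mathcal S_\xi$ we have $X=0$ and $DX=P_{L^\perp}$. By \eqref{e:flat},
\begin{equation}\label{e:Xdiv}
 \diver_SX=1+t\qquad\text{for }z\in\mathcal S_\xi\text{ and all }S .
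\end{equation}

\subsection{The choice of the cone}

Fix $\eta\in C_c^\infty((2/3,3/2))$ with $\eta\ge0$ and $\int\eta(r)r^{m-2}\dd r=1$. For $\kappa\in K$ define a vector field by means of the sheets of $\CC$:
\[
 Y_\kappa=\eta(r)\zeta_0(p)\kappa(p)\,\zeta(2x/|z|)\,\nabla x .
\]
It is supported in $A_1$. For small $\xi$, each point of its support has exactly one sheet of $F_\xi$; call its distance function $x_\xi$. Let
\[
 \Phi_V(\xi)[\kappa]=\int x_\xi\,\nabla x_\xi\cdot Y_\kappa\dd\mu_V .
\]
We have $\Phi_{\CC}(0)=0$. The derivative of $\Phi_\CC$ at $0$ is a non-zero multiple of the form $\int\zeta_0\,\xi\,\kappa$, so it is invertible. Moreover $\Phi_V\to\Phi_\CC$ in $C^1$ as $V\to\CC$.

Hence, for $V$ near $\CC$, the map $\Phi_V$ has a unique small zero $\xi(V)$, and $\xi(V)\to0$ as $V\to\CC$. For every small $\xi'$,
\begin{equation}\label{e:xi}
 |\xi(V)-\xi'|^2\lesssim|\Phi_V(\xi')|^2\lesssim\int_{A_1}e_{\xi'}\dd V .
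\end{equation}
The \emph{excess} of $V$ is
\[
 \Exc(V)=\int_{A_2}e_{\xi(V)}\dd V .
\]

\section{The varifold near a crossing cone}\label{s:near}

In this section $V$ is an admissible varifold in $B_{2^{20}}$ which is close to $\CC$ in the weak topology. We take $\xi=\xi(V)$ and mostly drop it from the notation. The symbol $o(1)$ denotes a quantity that tends to zero as $V\to\CC$, all other parameters being fixed. Put
\[
 E_k=\int_{A_k}e\dd V,\qquad E=E_{16},\qquad T=\int_{A_8}t\dd V,\qquad D=\Theta_V(2^{18})-\Theta_V(2^{-18}).
\]
Then $E$, $D$ and $h$ are $o(1)$. Let $r_*=2^{-20}\rho$. By monotonicity, $\mu_V(B_r(z))\lesssim r^m$ for $z\in A_{16}$ and $r\le r_*$.

The plan is as follows. We approximate $V$ by a Lipschitz graph over the immersed comparison cone. The part of $V$ that the graph misses is controlled by the tilt $T$ along the crossing. In turn, $T$ is controlled by a loss of mass, as in Example~\ref{x:scherk}.

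\subsection{The Lipschitz graph}

Let $\lambda>0$ be small. Denote by $G$ the set of $z\in A_{15}$ at which the blow-ups of $V$ converge to a hyperplane with positive integer multiplicity, and at which
\[
 \int_{B_r(z)}e\dd V\le\lambda r^m\qquad\text{for all }r\le r_* .
\]
The Besicovitch covering theorem gives
\begin{equation}\label{e:weak}
 \mu_V(A_k\setminus G)\lesssim\lambda^{-1}E_{k+1},\qquad k\le15 .
\end{equation}

At $z\in G$ the value of $e$ on the tangent plane is at most $\lambda/\omega_m<\rho^2$. So $z$ selects one sheet $q(z)$, and $|x(z)|\lesssim\sqrt\lambda$. The function $x$ of this sheet is defined on $B_{r_*}(z)$. Let $V^z$ be the restriction of $V$ to this ball and to the planes with $1-(\nu\cdot\nabla x)^2<\rho^2$. This is the part of $V$ that follows the same sheet as $z$.

\begin{lemma}\label{l:blow}
Let $V_j\to\CC$, $\lambda_j\to0$ and $r_j\to0$, and let $z_j$ belong to the set $G$ of $V_j$ and $\lambda_j$. Translate $V_j^{z_j}$ by $-z_j$ and magnify it by $1/r_j$. Then every limit is a hyperplane through $0$ of multiplicity one, orthogonal to $\lim\nabla x(z_j)$.
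\end{lemma}

(In this lemma and in other arguments by contradiction, $V_j$ denotes a sequence of varifolds.)

\begin{proof}
We may assume $z_j\to z_\infty\in\spt\mu_\CC$. Let $W$ be a blow-up of $V_j$ at $z_j$, at any scales tending to zero. Then $\int e_0(z_\infty,\nu)\dd W=0$. By Lemma~\ref{l:flat},~1., $W$ is a sum of hyperplanes parallel to the sheets of $\CC$ through $z_\infty$. The blow-ups of $V_j^{z_j}$ converge to the sum of those which are parallel to the selected sheet.

If these planes have distances $d_1,d_2,\dots$ from the origin, their mass ratio in $B_R$ is the continuous function
\[
 g(R)=\sum_i(1-d_i^2/R^2)_+^{m/2}.
\]
Let $g_j(r)$ be the mass ratio of $V_j^{z_j}$ in $B_r(z_j)$. It suffices to show that $g_j(r_j)\to1$ for \emph{every} sequence $r_j\to0$, since then $g\equiv1$. Fix $\eps\in(0,1)$.

Suppose $g_j(r_j)\ge1+\eps$ along a subsequence. Near $z_\infty$ only one smooth sheet of $\CC$ is counted. So there is $r_0>0$ such that, for each fixed $r>0$, we have $g_j<1+\eps$ on $[r,r_0]$ for large $j$. Hence $s_j=\sup\{r\le r_0 : g_j(r)\ge1+\eps\}$ tends to zero. Blowing up at the scales $s_j$ gives $g(1)\ge1+\eps\ge g(R)$ for all $R>1$. The first inequality requires at least two planes, and then $g(\infty)\ge2$. This is a contradiction.

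Suppose $g_j(r_j)\le1-\eps$ along a subsequence. As $g_j(0+)\ge1$, the number $s_j=\inf\{r : g_j(r)\le1-\eps\}$ lies in $(0,r_j]$. Blowing up at the scales $s_j$ gives $g(1)\le1-\eps\le g(R)$ for all $R<1$. The first inequality says that no plane contains the origin. Then $g(R)=0$ for small $R$, again a contradiction.
\end{proof}

For a section $v$ let $\|v\|_{\Lip}=\sup|v|+\sup|\nabla v|$. For $k\le13$ define
\[
 N_k=\mu_V(A_k\setminus G)+\operatorname{vol}\big(M_k\setminus q(G)\big).
\]

\begin{lemma}\label{l:graph}
For every $\eps_0\in(0,r_*)$ there is $\lambda>0$ such that the following holds for $V$ close enough to $\CC$.

1. The density of $V$ is $1$ on $G$, and $q$ is injective on $G$. There is a section $v$ on $M_{14}$ with $\|v\|_{\Lip}\le\eps_0$ such that $z=(F+v\nu_\xi)(q(z))$ whenever $z\in G$ and $q(z)\in M_{14}$.

2. $N_k\lesssim\mu_V(A_{k+1}\setminus G)$ for $k\le13$, with a constant independent of $\eps_0$ and $\lambda$.
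\end{lemma}

\begin{proof}
1. The claim on the density follows from Lemma~\ref{l:blow}, applied with very small $r_j$. Let $y(z)=z-F(q(z))$, so that $|y|\lesssim\sqrt\lambda$. We claim that, given $\eps>0$, for small $\lambda$ and $V$ near $\CC$ we have
\[
 |y(z)-y(z')|\le\eps\dist(q(z),q(z'))\qquad\text{for }z,z'\in G .
\]
Otherwise there are $V_j\to\CC$, $\lambda_j\to0$ and pairs $z_j\ne z_j'$ which violate this. Then $\dist(q(z_j),q(z_j'))\to0$. So the two points select the same local sheet, $|z_j-z_j'|\to0$, and
\[
 |x(z_j)-x(z_j')|\ge c_\eps|z_j-z_j'| .
\]
Apply Lemma~\ref{l:blow} at both points with $r_j=|z_j-z_j'|$. The single limit plane contains the limits of both points, so $|x(z_j)-x(z_j')|=o(r_j)$. This proves the claim.

Now extend each coordinate of $y$ from $q(G)$ to $M_{14}$, keeping its bound and its Lipschitz constant, and take the normal component.

2. Fix $\lambda$. Away from $\mathcal S_\xi$ the varifold converges smoothly as $V\to\CC$, and $E=o(1)$. Hence, for any $d_0>0$ and $V$ near $\CC$, all points of $\spt\mu_V\cap A_{15}$ with $d\ge d_0$ belong to $G$. In particular, every point of $M_{13}$ is within $o(1)$ of $q(G)$.

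For almost every $q_0\in M_k\setminus q(G)$ there is therefore a small disc $U\subset M$, with centre $q_0$ and radius $r\ge\dist(q_0,q(G))$, in which $q(G)$ has volume at most $\omega_mr^m/5$. Indeed, take $r$ equal to this distance if it is positive, and use the Lebesgue density theorem otherwise.

Choose $z\in G$ with $\dist(q(z),q_0)\le2r$. By Lemma~\ref{l:blow}, if $\lambda$ is small, the part of $V^z$ which lies over $U$ and in $B_{10r}(z)$ has mass at least $\frac34\omega_mr^m$. The points of $G$ in this part select the same sheet as $z$. By 1.\ their mass is at most $\frac14\omega_mr^m$. So mass at least $\frac12\omega_mr^m$ lies over $U$ and outside $G$.

Apply Vitali's covering lemma to the discs $U$. No point of $\R^{m+1}$ lies over more than two disjoint discs, and 2.\ follows.
\end{proof}

Let $\Gamma$ be the varifold of the map $F+v\nu_\xi$ on $M_{14}$, and put
\[
 Q_k=\int_{M_k}\big(v^2+|\nabla v|^2\big),\qquad \|v\|^2=\int_{M_{11}}v^2 .
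\]
Almost everywhere on $G\cap A_{13}$ the tangent planes of $V$ and $\Gamma$ agree, and $e$ is comparable to $v^2+|\nabla v|^2$. Therefore
\begin{equation}\label{e:compare}
 Q_k\lesssim E_{k+1}+N_k,\qquad E_k\lesssim Q_{k+1}+N_k,\qquad |V-\Gamma|(A_k)\lesssim N_{k+1},
\end{equation}
whenever the terms are defined. Here $|V-\Gamma|(A_k)$ is the total variation over $A_k$, and the constants do not depend on $\lambda$. With \eqref{e:weak} we get
\begin{equation}\label{e:allE}
 N_{13}+Q_{13}\le C_\lambda E .
\end{equation}
Since $v$ is Lipschitz, this implies $\sup_{M_{13}}|v|=o(1)$.

We also record what smooth convergence gives. For each $d_0>0$ and $V$ near $\CC$,
\begin{equation}\label{e:away}
 V=\Gamma\ \text{ over }A_{12}\cap\{d\ge d_0\},\qquad |\nabla v|=o(1)\ \text{ on }M_{12}\cap\{d\circ F\ge d_0\}.
\end{equation}

\subsection{Where the graph fails}

Estimate \eqref{e:weak} has a large constant. The next lemma replaces it by a small one, at the price of the tilt $T$. This is the only place where admissibility is used.

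\begin{lemma}\label{l:conc}
Fix $\lambda$ and $\eps>0$. If $V$ is close enough to $\CC$, then
\[
 \mu_V(A_7\setminus G)\le\eps E+C_{\lambda,\eps}T .
\]
\end{lemma}

\begin{proof}
We use two more parameters: $\lambda_1>0$, small depending on $\lambda$ and $\CC$, and then $\tau>0$.

Discard the points $z\in A_7$ for which $\int_{B_r(z)}t\dd V>\tau r^m$ for some $r\le r_*$. By the Besicovitch theorem their mass is $\lesssim T/\tau$.

For almost every remaining point $z\in A_7\setminus G$ there is a largest radius $r=r(z)\le r_*$ with $\int_{B_r(z)}e\dd V\ge\lambda_1r^m$. These radii are $o(1)$, since $E=o(1)$. By Vitali's lemma there are disjoint balls $B_{r(z_i)}(z_i)$ whose fivefold enlargements cover the remaining points. They satisfy $\sum_i\lambda_1r(z_i)^m\le E$. So it is enough to show that, for small $\tau$ and $V$ near $\CC$, each such ball satisfies
\begin{equation}\label{e:ball}
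 \mu_V\big(B_{5r}(z)\setminus G\big)\le\eps\lambda_1r^m .
\end{equation}

Suppose that \eqref{e:ball} fails for $V_j\to\CC$, $\tau_j\to0$ and balls $B_{r_j}(z_j)$. We may assume $z_j\to z_\infty$. This point lies on the crossing set of $\CC$, since elsewhere $e\to0$ uniformly on $V_j$.

Let $W$ be a blow-up of $V_j$ at $z_j$ at the scales $r_j$. The density of $\CC$ at $z_\infty$ is $2$, so monotonicity gives $\Theta_W\le2$. Since $\tau_j\to0$, the tangent planes of $W$ contain $L(z_\infty)$. By the maximality of $r_j$,
\begin{equation}\label{e:Wsmall}
 \int_{B_R}e_0(z_\infty,\nu)\dd W\le\lambda_1R^m\qquad\text{for }R\ge1 .
\end{equation}

Apply Lemma~\ref{l:flat},~2. In case (b) the $V_j$ are not cycles modulo $2$ for large $j$. Moreover, by \eqref{e:Wsmall}, both $S_1$ and $S_2$ are within $O(\sqrt{\lambda_1})$ of sheets of $\CC$ at $z_\infty$. So a crossing angle is within $O(\sqrt{\lambda_1})$ of $\pi/3$. The set of crossing angles is compact, so for small $\lambda_1$ this contradicts admissibility.

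Thus $W$ is a sum of at most two hyperplanes. By \eqref{e:Wsmall}, $e_0(z_\infty,\nu)\le C_1\lambda_1$ on them, with $C_1=C_1(m)$. Consequently
\begin{equation}\label{e:plus}
 r_j^{-m}\int_{B_{6r_j}(z_j)}(e-C_1\lambda_1)_+\dd V_j\to0 .
\end{equation}

Almost every $z'\in B_{5r_j}(z_j)\setminus G$ has a radius $s\le r_*$ with $\int_{B_s(z')}e\dd V_j>\lambda s^m$. We cannot have $s>r_*/6$, since $E\to0$. Nor can we have $r_j\le s\le r_*/6$, since then $B_s(z')\subset B_{6s}(z_j)$ and the integral is at most $6^m\lambda_1s^m<\lambda s^m$. So $s<r_j$, and for small $\lambda_1$,
\[
 \int_{B_s(z')}(e-C_1\lambda_1)_+\dd V_j\ge\lambda s^m/2 .
\]
The Besicovitch theorem and \eqref{e:plus} give $\mu_{V_j}(B_{5r_j}(z_j)\setminus G)=o(r_j^m)$. This contradicts the failure of \eqref{e:ball}.
\end{proof}

\subsection{The linear equation}

The area of a normal graph is $\int\mathcal F(q,v,\nabla v)$, where
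\[
 \mathcal F(q,x,P)=1-Hx+\tfrac12|P|^2+\tfrac12(H^2-|A|^2)x^2+\text{higher order terms}.
\]
Let $Y$ be a $C^1$ field with compact support in $A_{k+1}$, $k\le11$. Along the graph, write it as $(Z,\psi)$ in the coordinates $(q,x)$. Thus $\psi=Y\cdot\nabla x$, and $\|Z\|_{\Lip}+\|\psi\|_{\Lip}\lesssim\|Y\|_{C^1}$. The usual formulas for outer and inner variations give
\[
 \delta\Gamma(Y)=\int\big(\mathcal F_x\psi+\mathcal F_P\cdot\nabla\psi\big)
 +\int\big(\mathcal F\diver Z+\mathcal F_q\cdot Z-\nabla v\cdot\nabla_{\mathcal F_P}Z\big).
\]
The constant term of $\mathcal F$ contributes $\int\diver Z=0$. Using \eqref{e:H} we obtain
\begin{equation}\label{e:var}
 \delta\Gamma(Y)=\int\big(\nabla v\cdot\nabla\psi-|A|^2v\psi-H\psi\big)
 +O\Big(\|Y\|_{C^1}\Big(Q_{k+2}+h\int_{M_{k+2}}|v|\Big)\Big).
\end{equation}
This holds for any section with $\|v\|_{\Lip}\le\eps_0$.

Because the sheets are transversal, their normal velocities can be prescribed independently. This gives an equation on all of $M$, across the crossing.

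\begin{lemma}\label{l:jacobi}
If $\psi$ is a Lipschitz section with compact support in $M_k$, $k\le11$, then
\begin{equation}\label{e:jacobi}
 \Big|\int\big(\nabla v\cdot\nabla\psi-|A|^2v\psi-H\psi\big)\Big|\lesssim\|\psi\|_{\Lip}\,\big(N_{k+2}+Q_{k+2}+h^2\big).
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may assume that $\psi$ is smooth. Let
\[
 Y(z)=\sum_{\text{sheets }i\text{ at }z}\zeta(2x_i/|z|)\,\psi(q_i)\,\big(\chi a_i+(1-\chi)\nabla x_i\big).
\]
Then $\|Y\|_{C^1}\lesssim\|\psi\|_{\Lip}$. On the graph over one sheet, say the first, we have $|x_1|\le\rho|z|/4$. If the term of a second sheet is not zero there, then $\chi=1$, and this term is orthogonal to $\nabla x_1$. So $Y\cdot\nabla x_1=\psi(q_1)$.

Since $\delta V(Y)=0$, \eqref{e:compare} gives $|\delta\Gamma(Y)|\lesssim\|Y\|_{C^1}N_{k+2}$. Now use \eqref{e:var}.
\end{proof}

Taking $\psi=\theta^2v$, with a cut-off function $\theta$ supported in $M_k$, we get
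\begin{equation}\label{e:cacc}
 \int\theta^2|\nabla v|^2\le C_\theta\big(\|v\|^2+h^2\big)+C\|\theta^2v\|_{\Lip}\,\big(N_{k+2}+Q_{k+2}\big).
\end{equation}

The error in \eqref{e:jacobi} is of order $E$, rather than $\sqrt E$. The next lemma preserves this order, which is essential when the link is not integrable.

\begin{lemma}\label{l:linear}
Fix $\lambda$. If $V$ is close enough to $\CC$, then
\[
 \int_{M_{11}}|v|+h\le C_\lambda\big(\sqrt D+E\big).
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\lambda$. Let $\sigma=\sqrt D+E$, $w=v/r$ and $\bar w=w(1,\cdot)$.

On the graph, $|z\cdot\nu|$ is comparable to $|v-r\partial_rv|=r^2|\partial_rw|$. We use \eqref{e:mono} on $q(G)$ and \eqref{e:allE} on its complement. This gives
\begin{equation}\label{e:radial}
 \int_{M_{11}}|\partial_rw|\lesssim\sigma,\qquad\text{so}\qquad \int_\Sigma|w(r,\cdot)-\bar w|\lesssim\sigma\quad\text{for }2^{-11}<r<2^{11}.
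\end{equation}

Let $\psi$ be a $C^1$ section on $\Sigma$ with $\mathcal L_\xi\psi$ bounded. Insert $\eta(r)\psi(p)$ in \eqref{e:jacobi}, integrate by parts on $\Sigma$, and replace $w$ by $\bar w$ using \eqref{e:radial}. Since $\int\eta'r^{m-1}\dd r=-(m-1)$, we get
\begin{equation}\label{e:link}
 \Big|\int_\Sigma\big(\bar w\,\mathcal L_\xi\psi+H\psi\big)\Big|\lesssim\big(\|\psi\|_{\Lip}+\|\mathcal L_\xi\psi\|_{\infty}\big)(\sigma+h^2).
\end{equation}

If $h>0$, take $\psi=\Grad(u_\xi)/h\in K$. Then $\|\mathcal L_\xi\psi\|_\infty=o(1)$, and \eqref{e:H} gives
\begin{equation}\label{e:hbound}
 h\lesssim\sigma+o(1)\|\bar w\|_{L^1}.
\end{equation}

Next we use the choice of $\xi$. By \eqref{e:away}, $V=\Gamma$ on the support of $Y_\kappa$. The equation $\Phi_V(\xi)=0$ therefore gives $|\int v\,\eta\,\zeta_0\kappa|\le o(1)\int_{M_2}|v|$ for unit $\kappa\in K$. With \eqref{e:radial},
\begin{equation}\label{e:orth}
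 \Big|\int_\Sigma\zeta_0\bar w\kappa\Big|\lesssim\sigma+o(1)\|\bar w\|_{L^1}.
\end{equation}

The operator $\mathcal L_0+\zeta_0\Pi\colon W^{2,2m}\to L^{2m}$ has index zero, and it is injective. Indeed, if $\mathcal L_0\psi+\zeta_0\Pi\psi=0$, pairing with $\Pi\psi$ gives $\Pi\psi=0$; then $\psi\in K$, so $\psi=0$. Hence $\mathcal L_\xi+\zeta_0\Pi$ has a uniformly bounded inverse for small $\xi$.

Solve $\mathcal L_\xi\psi+\zeta_0\Pi\psi=\operatorname{sgn}\bar w$. By the Sobolev embedding, $\|\psi\|_{C^1}+\|\mathcal L_\xi\psi\|_\infty\lesssim1$. Now \eqref{e:link} and \eqref{e:orth} yield
\[
 \|\bar w\|_{L^1}\lesssim h+\sigma+o(1)\|\bar w\|_{L^1}.
\]
Together with \eqref{e:hbound} and \eqref{e:radial} this proves the lemma.
\end{proof}

\subsection{The mass}

Fix a smooth radial function $\varphi\ge0$ with compact support in $A_9$ and $\varphi=1$ on $A_8$. Let $c_\varphi=m\omega_m\int\varphi(r)r^{m-1}\dd r$.

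\begin{lemma}\label{l:mass}
Fix $\lambda$ and $\eps>0$. If $V$ is close enough to $\CC$, then
\[
 T\le c_\varphi\big(\Theta_\xi-\Theta_V(1)\big)+\eps E+C_{\lambda,\eps}\big(\|v\|^2+h^2+D\big).
\]
\end{lemma}

\begin{proof}
Consider the function
\[
 \Psi(z,\nu)=\varphi-\diver_S(\varphi X)+\varphi\,t .
\]
By stationarity and monotonicity,
\begin{equation}\label{e:Psi}
 T\le\int\varphi t\dd V=\int\Psi\dd V-\int\varphi\dd\mu_V=\int\Psi\dd V-c_\varphi\Theta_V(1)+O(D).
\end{equation}
By \eqref{e:Xdiv}, $\Psi$ vanishes over $\mathcal S_\xi$ for \emph{all} $\nu$. Hence
\begin{equation}\label{e:Psismall}
 |\Psi|+|D_\nu\Psi|+|D_\nu^2\Psi|\lesssim d(z).
\end{equation}
Let $d_0>0$. By \eqref{e:away}, $V$ and $\Gamma$ differ only where $d<d_0$. So \eqref{e:compare} and \eqref{e:allE} give
\begin{equation}\label{e:replace}
 \int\Psi\dd V\le\int\Psi\dd\Gamma+C_\lambda d_0E .
\end{equation}

For $s\in[0,1]$ let $\Gamma_s$ be the graph of $sv$, and put
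\[
 I(s)=\int\Psi\dd\Gamma_s=\int\varphi\dd\mu_{\Gamma_s}-\delta\Gamma_s(\varphi X)+\int\varphi t\dd\Gamma_s .
\]
We examine the three terms at $s=0$.
\begin{itemize}
\item The first has the value $c_\varphi\Theta_\xi$. Its derivative is $-\int\varphi Hv$, because $\nabla\varphi$ is radial and so tangent to the cone.
\item In the second, the normal component is $\psi=s\varphi\chi v$ by \eqref{e:Xnormal}. By \eqref{e:var} this term is $O(s^2)+O(sh\|v\|)$.
\item The third is $O(s^2)$, because $P_L\nabla x=0$ for both sheets.
\end{itemize}
Thus $I(0)=c_\varphi\Theta_\xi$ and $|I'(0)|\lesssim h\|v\|$.

Now write $I(s)$ as an integral over $M_{10}$ of a function of $(q,sv,s\nabla v)$. Its second derivatives in the last two arguments are bounded. By \eqref{e:Psismall}, those in the last argument alone are $O(d\circ F+|v|)$. Taylor's formula gives
\begin{equation}\label{e:taylor}
 I(1)\le c_\varphi\Theta_\xi+Ch\|v\|+C\int_{M_{10}}\Big((d\circ F+|v|)\,|\nabla v|^2+|v||\nabla v|+v^2\Big).
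\end{equation}

It remains to estimate the gradient terms. We have $\sup_{M_{10}}|v|=o(1)$ and $\int_{M_{10}}|v||\nabla v|\le d_0Q_{10}+\|v\|^2/d_0$. The region $\{d\circ F<d_0\}$ contributes at most $d_0Q_{10}$ to the integral of $(d\circ F)|\nabla v|^2$. On the rest of $M_{10}$ use \eqref{e:cacc}, with $\theta$ supported in $M_{11}\cap\{d\circ F\ge d_0/2\}$. By \eqref{e:away}, $\|\theta^2v\|_{\Lip}=o(1)$. Altogether,
\[
 I(1)\le c_\varphi\Theta_\xi+\big(C_\lambda d_0+o(1)\big)E+C_{d_0}\big(\|v\|^2+h^2\big).
\]
Combine this with \eqref{e:Psi} and \eqref{e:replace}, and choose $d_0$ small.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{p:main}
There are constants $\Lambda,C>0$ and a neighbourhood $\mathcal U$ of $\CC$ such that every admissible $V\in\mathcal U$ satisfies
\begin{equation}\label{e:main}
 \Exc(V)+\Lambda\big(\Theta_V(1)-\Theta_0\big)\le\frac12\max_{k\in\mathbb Z,\ |k|\le14}\Exc(V_k)+CD^\beta .
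\end{equation}
\end{proposition}

\begin{proof}
The dilates $2^{-k}A_2$, $|k|\le14$, cover $A_{16}$. Since $2^{\pm1}A_1\subset A_2$, \eqref{e:xi} gives
\[
 |\xi(V_k)-\xi(V_{k+1})|^2\lesssim\Exc(V_k).
\]
With \eqref{e:change} we obtain $E\lesssim\max_{|k|\le14}\Exc(V_k)$. So it suffices to prove \eqref{e:main} with $4\eps E$ in place of the first term on the right, for one small $\eps$ depending only on $\CC$.

By \eqref{e:compare}, and \eqref{e:cacc} with $\theta=1$ on $M_3$ and $k=4$,
\[
 \Exc(V)=E_2\le C_0\eps_0E+C_0\big(\|v\|^2+h^2+N_6\big),
\]
where $C_0$ does not depend on $\eps_0$ or $\lambda$. Choose $\eps_0$ with $C_0\eps_0\le\eps$, and then $\lambda$ by Lemma~\ref{l:graph}.

Lemma~\ref{l:graph},~2.\ and Lemma~\ref{l:conc} give a constant $\Lambda_1>0$ with $C_0N_6\le\eps E+\Lambda_1T$. Put $\Lambda=c_\varphi\Lambda_1$. Apply Lemma~\ref{l:mass} with $\eps/\Lambda_1$, and then \eqref{e:loj}. We get
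\begin{equation}\label{e:almost}
 \Exc(V)+\Lambda\big(\Theta_V(1)-\Theta_0\big)\le3\eps E+C\big(\|v\|^2+h^{2\beta}+D\big).
\end{equation}

For every $\eps'>0$, Rellich's theorem gives the interpolation inequality
\[
 \|v\|^2\le\eps'Q_{11}+C_{\eps'}\Big(\int_{M_{11}}|v|\Big)^2 .
\]
By \eqref{e:allE} and Lemma~\ref{l:linear}, the last term of \eqref{e:almost} is therefore at most
\[
 \tfrac\eps2E+C\big(D^\beta+E^{2\beta}\big).
\]
Finally $2\beta>1$ and $E=o(1)$, so $CE^{2\beta}\le\eps E/2$ for $V$ near $\CC$.
\end{proof}

\section{Two variants of the main result}

At a point we have $\Theta_V\ge\Theta_0$, so both terms on the left of \eqref{e:main} are non-negative. The estimate then forces the mass ratio to decrease too quickly for the cone to drift.

\begin{theorem}\label{t:unique}
Let $\CC$ be a crossing cone, and let $V$ be admissible in a neighbourhood of $0$ with $\CC\in\VarTan_0V$. Then $\VarTan_0V=\{\CC\}$, and
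\[
 0\le\Theta_V(r)-\Theta_0\le C_V|\log r|^{-\beta}\qquad\text{for small }r .
\]
\end{theorem}

\begin{proof}
For large integers $s$ put
\[
 b_s=\Theta_V(2^{-s})-\Theta_0,\qquad \delta_s=b_s-b_{s+1}.
\]
Then $b_s\downarrow0$. Call $s$ \emph{good} if $V_s\in\mathcal U$.

\medskip
\noindent\textbf{1. Intervals of good scales.}
Suppose that all integers within $14\ell$ of $s$ are good. Apply \eqref{e:main} to $V_s$, and then $\ell$ more times to the excess on its right side. The excess is bounded, so
\begin{equation}\label{e:iter}
 b_s\lesssim2^{-\ell}+\max_{|s'-s|\le14\ell+18}\delta_{s'}^{\,\beta}.
\end{equation}

Let $J$ be an interval of good integers whose first element $a$ is large. Consider the subintervals
\[
 J_i=\{s\in J : 2^{-i-1}<b_s\le2^{-i}\}.
\]
Take $\ell=i+\ell_0$ in \eqref{e:iter}, with $\ell_0$ a large constant. Then any $28\ell+37$ consecutive elements of $J_i$ include one with $\delta_s\gtrsim2^{-i/\beta}$. Since $\sum_{s\in J_i}\delta_s\le2^{-i}$, we get
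\begin{equation}\label{e:count}
 \#J_i\lesssim i\,2^{i(1/\beta-1)} .
\end{equation}
By the Cauchy--Schwarz inequality,
\[
 \sum_{s\in J_i}\sqrt{\delta_s}\lesssim\big(i\,2^{i(1/\beta-2)}\big)^{1/2}.
\]
As $\beta>1/2$, there is $\gamma\in(0,1/2)$ such that
\begin{equation}\label{e:sum}
 \sum_{s\in J}\sqrt{\delta_s}\lesssim b_a^{\,\gamma}.
\end{equation}

\medskip
\noindent\textbf{2. The distance travelled.}
Fix a non-zero $\phi\in C_c^\infty((1/2,1))$ with $\phi\ge0$. For $g\in C^1(\Sph^m)$ let $\tilde g(z)=\phi(|z|)\,g(z/|z|)$. For real $s$ put
\[
 \Delta(s)=\sup_{\|g\|_{C^1}\le1}\Big|\int\tilde g\dd\mu_{V_s}-\int\tilde g\dd\mu_\CC\Big| .
\]
Stationarity, tested with the field $\tilde g(z)\,z$, gives
\[
 \frac{\mathrm d}{\mathrm ds}\int\tilde g\dd\mu_{V_s}=\log2\int(z\cdot\nu)(\nu\cdot\nabla\tilde g)\dd V_s .
\]
By \eqref{e:mono} and the Cauchy--Schwarz inequality, for large integers $s$,
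\begin{equation}\label{e:step}
 |\Delta(s')-\Delta(s)|\lesssim\sqrt{\delta_s}+\sqrt{\delta_{s+1}}\qquad\text{for }s'\in[s,s+1].
\end{equation}

Every tangent to $V$ at $0$ is an integral cone, and so it is determined by the integrals of the functions $\tilde g$. Hence, for $s_j\to\infty$, we have $V_{s_j}\to\CC$ if and only if $\Delta(s_j)\to0$. In particular there is $\Delta_0>0$ such that every large integer $s$ with $\Delta(s)\le\Delta_0$ is good.

\medskip
\noindent\textbf{3. Conclusion.}
Since $\CC$ is a tangent, there are integers $a_j\to\infty$ with $\Delta(a_j)\to0$. Suppose that $s\ge a_j$ and that all integers in $[a_j,s)$ are good. Then \eqref{e:sum} and \eqref{e:step} give
\[
 \Delta(s)\le\Delta(a_j)+Cb_{a_j}^{\,\gamma}.
\]
For large $j$ the right side is less than $\Delta_0$. By induction all integers $s\ge a_j$ are good, and the inequality holds for all real $s\ge a_j$. Letting $j\to\infty$ we get $\Delta(s)\to0$, that is, $V_s\to\CC$.

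Finally take $J=[a_j,\infty)\cap\mathbb Z$ for one large $j$. If $s\in J_i$, then \eqref{e:count} gives $s-a_j\lesssim2^{i/\beta}$. Hence $b_s\lesssim(s-a_j)^{-\beta}$, which is the stated rate.
\end{proof}

For cones we have $D=0$, and \eqref{e:main} determines the sign of the change of area.

\begin{theorem}\label{t:area}
Let $f\colon\Sigma\to\Sph^m$ be as in Definition~\ref{d:cone}. Let $W$ be a stationary integral $(m-1)$-varifold in $\Sph^m$ which is sufficiently close to the varifold of $f$. Assume that $W$ is a cycle modulo $2$, or that no crossing angle equals $\pi/3$. Then
\[
 \mu_W(\Sph^m)\le\operatorname{area}(f).
\]
Equality is possible only if $W$ is the varifold of a minimal immersion of $\Sigma$ that is smoothly close to $f$.
\end{theorem}

\begin{proof}
The cone $V$ over $W$ is admissible and close to $\CC$. We have $V_k=V$ and $D=0$. So \eqref{e:main} becomes
\[
 0\le\Exc(V)\le2\Lambda\big(\Theta_0-\Theta_V(1)\big).
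\]
This is the inequality. In the case of equality $\Exc(V)=0$, hence $E=0$. By \eqref{e:allE} and \eqref{e:compare}, $v=0$ on $M_{13}$ and $V=\Gamma$ over $A_{12}$. Thus $W$ is the varifold of $f_{u_\xi}$. This immersion is minimal, since $h=0$ by Lemma~\ref{l:linear}.
\end{proof}

In particular, if $f$ has a double point, every closed embedded minimal hypersurface of $\Sph^m$ close to it as a varifold has strictly smaller area, however it was constructed.

\begin{remark}\label{r:limits}
We indicate where the hypotheses enter.

A crossing of two lines at the angle $\pi/3$ can split into two triple junctions. This has no tilt along the axis, and the proof of Lemma~\ref{l:conc} fails for it. Triple points are similar: there are non-flat complete minimal surfaces in $\R^3$ with three planar ends \cite{Kusner}, and $T$ gives no control of a small copy of such a surface. Higher multiplicity is excluded by Lemma~\ref{l:blow}. We leave these cases open.

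Estimate \eqref{e:main} is one-sided by necessity. The cones over Lawson's surfaces have $D=0$, yet their density is smaller than that of the limiting pair of hyperplanes. For this reason our argument says nothing about tangents at infinity.
\end{remark}

\end{document}
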